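\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Rationality specializes up to the Tsen--Lang bound,\\ and no further}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\C{\text{\bf C}}
\def\P{\text{\bf P}}
\def\m{\mathfrak{m}}
\def\arrow{\rightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

A complex variety is {\it rational }if it has a dense open subset in common with a projective space. Rationality is said to {\it specialize }in a family if rationality of the geometric generic fiber forces rationality of the special fiber. This can fail when the special fiber is singular. How mild do the singularities have to be?

The classes of the minimal model program do not give the answer. Klt singularities are mild enough in dimension 3 \cite{DFF, HM}, but Totaro found terminal counterexamples in all dimensions at least 5 \cite{Totaro}, and Perry did the same in dimension 4 \cite{Perry}. At the other extreme, Nicaise and Shinder proved that stable rationality specializes in smooth families \cite{NS}, and Kontsevich and Tschinkel proved this for rationality, and indeed for birational equivalence \cite{KT}.

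The last two papers allow some singularities, under assumptions that involve the total space. Nicaise and Shinder take a smooth total space and a fiber with ordinary double points along a smooth subvariety, and they require the resulting quadric bundle to have a section. Kontsevich and Tschinkel require the pair formed by the total space and the fiber to have ``B-rational singularities'', a condition to be checked on a resolution. See also \cite[Theorem 25]{HT}. A wide gap remains between these results and the counterexamples.

In this paper, we give a criterion which involves only the quadratic terms of the equations of the special fiber. For a normal fiber with hypersurface singularities, it says that rationality and birational equivalence specialize provided that
\begin{quote}
for every $s\geq 0$, the singular points at which the Hessian has rank at most $2^s$ form a set of dimension less than $s$.
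\end{quote}
The higher-order terms, the singular locus and the total space are otherwise arbitrary. There is a similar bound for all complete intersection singularities (Theorem \ref{main}). The number $2^s$ is optimal: for every $s\geq 2$, there is a counterexample in which the condition is violated only at one generic point, where the rank is too small by 1 (Theorem \ref{example}).

These examples yield a converse to the theorem of Kontsevich and Tschinkel. Consider any condition on singularities which is \'etale local, open in families, and preserved by taking the product with a line. If it admits even one singular complete intersection point, then rationality does not specialize among the varieties that satisfy it (Theorem \ref{converse}). So, for complete intersections, no strengthening of ``terminal'' of this kind can work, short of smoothness. Finally, for normal fibers we remove the section from the theorem of Nicaise and Shinder, and prove it for rationality as well (Theorem \ref{nodes}).

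The positive results use the invariant of \cite{KT}, one point at a time. In Theorem \ref{main} the singularities are too varied to be resolved explicitly. We show instead that each one also occurs on a birational modification of a smooth family, as the only nonsmooth point in a fiber of the modification. That forces its contribution to vanish. The examples are a fiberwise version of the cones in \cite{Totaro}, applied to Schreieder's irrational quadric bundles \cite{Schreieder}.

Several questions are not settled here. What is the optimal bound for complete intersections that are not hypersurfaces? Does Theorem \ref{nodes} hold when the total space is singular? And what happens in mixed characteristic, where our use of weak factorization breaks down?

\section{The specialization theorem}

We work over $\C$. Varieties are irreducible. A {\it family }is a flat proper morphism $X\arrow C$ to a smooth connected curve with a marked point $0$. We write $X_0$ for the fiber over $0$, and $t$ for a local parameter at $0$. Points need not be closed. A point $x$ has residue field $\kappa(x)$, and $\dim x$ is the dimension of its closure.

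Let $x$ be a singular point of a variety which is a local complete intersection. Write $(O,\m)$ for the local ring, $T=(\m/\m^2)^*$, and $c=c(x)=\dim T-\dim O$. Thus $O$ is formally cut out by $c$ equations of order at least 2. Their quadratic parts $q_1,\ldots,q_c$ are quadratic forms on the $\kappa(x)$-vector space $T$, and they span the kernel of $S^2(\m/\m^2)\arrow \m^2/\m^3$. The {\it rank }$\rho(x)$ is the least rank of $\sum \xi_iq_i$ over all nonzero $\xi$ in $\overline{\kappa(x)}^{\,c}$. (Ranks of this kind are familiar from birational rigidity; see for example \cite{Pukhlikov}.) If $c=1$, then $\rho(x)$ is the rank of the Hessian at a general closed point of the closure of $x$.

\begin{theorem}
\label{main}
Let $X\arrow C$ and $X'\arrow C$ be families such that $X_0$ and $X_0'$ are normal varieties and local complete intersections. Suppose that every singular point $x$ of $X_0$ or $X_0'$ satisfies
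\begin{equation}
\label{bound}
\rho(x)>c\cdot 2^{\dim x}+(c-1)(2c+1),\qquad c=c(x).
\end{equation}
If the geometric generic fibers are birational, then $X_0$ and $X_0'$ are birational. The same holds for stable birational equivalence. In particular, if the geometric generic fiber of $X$ is rational or stably rational, then so is $X_0$.
\end{theorem}

For hypersurface singularities, (\ref{bound}) reads $\rho(x)>2^{\dim x}$, which is the condition stated in the introduction.

\begin{proof} (Theorem \ref{main})

Let $b_i(v,w)=q_i(v+w)-q_i(v)-q_i(w)$. Call the singular point $x$ {\it split }if there are vectors $e_1,\ldots,e_c$ in $T$ such that all the $q_i$ vanish on their span and the $c^2$ linear forms $b_i(e_j,\cdot)$ are linearly independent. For $c=1$, this means that the projective quadric $q_1=0$ has a smooth $\kappa(x)$-point. We will prove the theorem whenever all singular points are split. The inequality is used only in the following lemma.

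\begin{lemma}
\label{tsen}
A singular point which satisfies (\ref{bound}) is split.
\end{lemma}

\begin{proof}
Write $\kappa=\kappa(x)$, $s=\dim x$ and $\rho=\rho(x)$. By the Tsen--Lang theorem, any $c$ quadratic forms over $\kappa$ in more than $c\cdot 2^s$ variables have a common nontrivial zero \cite[Proposition 1.2.6, Theorem 1.2.7]{Poonen}.

Let $0\leq j<c$. Suppose that we have found $e_1,\ldots,e_j$ such that all the $q_i$ vanish on their span and the forms $b_i(e_l,\cdot)$, $l\leq j$, span a subspace $W\subset T^*$ of dimension $jc$. Let $B\subset T_{\overline{\kappa}}$ be the closed cone of vectors $e$ such that $\sum\xi_ib_i(e,\cdot)$ lies in $W_{\overline{\kappa}}$ for some $\xi\in\P^{c-1}$. For fixed $\xi$, this condition defines a linear subspace of codimension at least $\rho-jc$. So $B$ has codimension at least $\rho-jc-(c-1)$. Its intersection with the annihilator $W^{\perp}$ therefore has codimension in $W^{\perp}$ at least
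$$\rho-2jc-(c-1)\geq \rho-(c-1)(2c+1)>c\cdot 2^s.$$
Hence a general $\kappa$-subspace of $W^{\perp}$ of dimension $c\cdot 2^s+1$ meets $B$ only at the origin. Take $e_{j+1}$ to be a nontrivial common zero of the $q_i$ in that subspace. Since $e_{j+1}\in W^{\perp}$, the $q_i$ vanish on the span of $e_1,\ldots,e_{j+1}$. Since $e_{j+1}\notin B$, the $c$ forms $b_i(e_{j+1},\cdot)$ are independent modulo $W$.
\end{proof}

Next, we show that at a split point the equations of any deformation can be made linear in $c$ of the variables. Write $\kappa\langle z\rangle$ for the ring of algebraic power series in variables $z$, that is, the henselization of $\kappa[z]$ at the origin.

\begin{lemma}
\label{normal}
Let $X\arrow C$ be flat, and let $x$ be a split singular point of $X_0$, with residue field $\kappa$. Then there is an isomorphism over $C$
$$O_{X,x}^h\cong \kappa\langle t,a,y,u\rangle\Big/\Big(g_i(t,a,y)+\sum_{j=1}^c a_{ij}u_j:\ 1\leq i\leq c\Big).$$
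Here $a=(a_{ij})$ is a $c\times c$ matrix of variables, $u=(u_1,\ldots,u_c)$, and $y$ is a further list of variables, possibly empty. Each $g_i$ vanishes at the origin, and its linear part is a multiple of $t$.
\end{lemma}

\begin{proof}
Choose a coefficient field $\kappa\supset\C$ in $O_{X,x}^h$, and lift a basis $z_1,\ldots,z_N$ of $T^*$ to that ring. This gives a surjection $\kappa\langle t,z\rangle\arrow O_{X,x}^h$. By flatness, the kernel is generated by $c$ elements $F_i$ whose reductions modulo $t$ have order 2 and quadratic parts $q_i$.

We choose the basis $z=(a,y,u)$ as follows. The forms $a_{ij}=b_i(e_j,\cdot)$ are independent and vanish on $e_1,\ldots,e_c$. Extend them by forms $y$ to a basis for the annihilator of these vectors, and let the $u_j$ satisfy $u_j(e_l)=\delta_{jl}$. Then $q_i-\sum_j a_{ij}u_j$ does not involve $u$. After adding multiples of $t$ to the $a_{ij}$, we have
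$$F_i=\gamma_it+h_i(t,a,y)+\sum_j a_{ij}u_j+(\text{terms of degree at least }3),$$
with $\gamma_i\in\kappa$ and $h_i$ a quadratic form.

For a $c\times c$ matrix $\epsilon$ of forms of degree $k-1$ in $(t,a,y,u)$, put
$$(L\epsilon)_i=\sum_j\epsilon_{ij}u_j+\sum_{l,j}\epsilon_{lj}\frac{\partial h_i}{\partial a_{lj}}.$$
Every $c$-tuple of forms of degree $k$ is the sum of some $L\epsilon$ and a $c$-tuple not involving $u$. This follows by induction on the degree $d$ in $u$. If $d\geq 1$, the terms of degree $d$ in $u$ can be written as $\sum_j\epsilon_{ij}u_j$ with $\epsilon$ of degree $d-1$ in $u$, and the second sum in $L\epsilon$ then has degree less than $d$ in $u$.

For $k\geq 3$, the substitution $a\mapsto a-\epsilon$ changes $F$ by $-L\epsilon$, up to terms of degree greater than $k$. Applying this for $k=3,4,\ldots$, we obtain formal power series $\alpha_{ij}(t,a,y,u)$ and $g_i(t,a,y)$ such that $\alpha-a$ has order at least 2 and
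\begin{equation}
\label{nested}
F_i(t,\alpha,y,u)=g_i(t,a,y)+\sum_j a_{ij}u_j.
\end{equation}

Now use the nested approximation theorem \cite{Popescu}, \cite[Theorem 1]{Popescunote}. It says that if a system of polynomial equations over $\kappa\langle z',z''\rangle$ has a formal solution in which certain unknowns depend only on $z'$, then it has an algebraic solution with the same property, agreeing with the formal one to any given order. The system (\ref{nested}) in the unknowns $g$ and $\alpha$ becomes polynomial if we add, as further unknowns, the coordinates of an \'etale neighborhood on which the $F_i$ are defined. So we can take $g$ and $\alpha$ to be algebraic, with the same linear parts. Then $a\mapsto\alpha$ defines an automorphism of $\kappa\langle t,a,y,u\rangle$, which gives the lemma.
\end{proof}

We need a pointwise form of the invariant of Kontsevich and Tschinkel \cite[sections 3 and 4]{KT}. Let $X$ be a variety of dimension $n+1$ with a dominant morphism to $C$, not necessarily proper. Choose a proper birational morphism $Y\arrow X$ such that $Y$ is smooth and $D=(Y_0)_{\text{red}}$ has simple normal crossings. A {\it stratum }is an irreducible component of an intersection of one or more components of $D$. For $x\in X_0$, define
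$$v_x(X)=\sum_Z(-1)^{n-\dim Z}\,[Z\times\P^{n-\dim Z}],$$
where $Z$ runs over the strata whose generic point maps to $x$. This lies in the free abelian group on the birational classes of complex $n$-folds. The next lemma is essentially in \cite{KT}. We include the proof because we need to modify the generic fiber while keeping track of $x$.

\begin{lemma}
\label{volume}
The element $v_x(X)$ is independent of $Y$, and has the following properties.
\begin{enumerate}
\item[(a)] If $X'\arrow X$ is proper and birational, then $v_x(X)=\sum_{x'\mapsto x}v_{x'}(X')$.
\item[(b)] If $X$ is normal at $x$, then $v_x(X)$ depends only on $O_{X,x}^h$, as a ring over $C$.
\item[(c)] If $X\arrow C$ is smooth at $x$, then $v_x(X)$ is the class of the closure of $x$ when $x$ is a generic point of $X_0$, and is zero otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Any two choices of $Y$ are connected, over $X$, by blow-ups and blow-downs along smooth centers having normal crossings with $D$. Indeed, we can compactify, use principalization to make the complement of a common open subset a divisor with simple normal crossings containing $D$, and apply the weak factorization theorem \cite[Theorem 0.3.1]{AKMW}. So consider one such blow-up, with irreducible center $W$ of codimension at least 2 and exceptional divisor $E$. If $W\not\subset D$, each stratum is replaced by its strict transform, and the sum does not change.

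Suppose that $W\subset D$, and let $I\neq\emptyset$ be the set of components of $D$ containing $W$. The new strata not contained in $E$ are the strict transforms of the old strata not contained in $W$. Let $V$ be a component of the intersection of $W$ with $l\geq 0$ components of $D$ outside $I$. The new strata in $E$ which map onto $V$ are projective bundles over $V$, indexed by the subsets $J\subset I$. They contribute $(-1)^{|J|+l}[V\times\P^{n-\dim V}]$. If $W$ is not a stratum, all subsets $J$ occur, and these terms add up to zero. If $W$ is a stratum, then $J=I$ is missing, and they add up to the contribution of the old stratum $V$. This proves independence of $Y$.

For (a), use the same $Y$ for $X$ and $X'$. For (b), let $(X',x')\arrow (X,x)$ be a normal connected \'etale neighborhood with $\kappa(x')=\kappa(x)$. We can use $Y\times_XX'$ to compute $v_{x'}(X')$. Its fiber over $x'$ is the fiber of $Y$ over $x$, with the same generic points of strata. For (c), shrink $X$ and take $Y=X$.
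\end{proof}

\begin{lemma}
\label{vanish}
Let $X\arrow C$ be a family such that $X_0$ is a normal variety. If $x$ is a split singular point of $X_0$, then $v_x(X)=0$.
\end{lemma}

\begin{proof}
Note that $X$ is a variety, normal along $X_0$. We use the notation of Lemma \ref{normal}, with $N=\dim T$ and $n=\dim X_0=\dim x+N-c$. We have $N-c>c$. For $c\geq 2$ this holds because $N-c\geq c^2$, and for $c=1$ because $X_0$ is normal.

Choose a variety $M$, smooth over $C$, and a point $m\in M_0$ with $O_{M,m}^h=\kappa\langle t,a,y\rangle$, such that the $g_i$ and $a_{ij}$ are regular functions on $M$. (Take a suitable \'etale neighborhood in $S\times C\times A^{N-c}$, where $S$ is a smooth variety with function field $\kappa$.) Then $M_0$ has dimension $n$, and $m$ is not a generic point of $M_0$. Define $W\subset M\times\P^c$ by the equations
$$g_iu_0+\sum_{j=1}^ca_{ij}u_j=0,\qquad 1\leq i\leq c.$$
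The projection $W\arrow M$ is an isomorphism where $\det(a)\neq 0$, and its fiber over $m$ is $\P^c_{\kappa}$.

At the point $p=[1,0,\ldots,0]$ of this fiber, we have $O_{W,p}^h\cong O_{X,x}^h$. At any other point of the fiber, some $u_j$ with $j\geq 1$ is nonzero. Since the derivatives of the $g_i$ with respect to $a$ vanish at $m$, the Jacobian matrix of our equations with respect to $a_{1j},\ldots,a_{cj}$ is $u_j$ times the identity there. So $W$ is smooth over $C$ of relative dimension $n$ at such a point. That point is not a generic point of $W_0$, because its dimension is at most $\dim x+c<n$.

In particular, $W$ is normal along the connected fiber $\P^c_{\kappa}$, so only one irreducible component of $W$ meets that fiber. It must be the component which is birational to $M$, since that one surjects onto $M$. Replace $W$ by this component. Lemma \ref{volume} now gives
$$0=v_m(M)=\sum_{w\mapsto m}v_w(W)=v_p(W)=v_x(X).$$
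\end{proof}

We can now finish the proof of Theorem \ref{main}. Put $v(X)=\sum_{x\in X_0}v_x(X)$. By Lemma \ref{volume}(a), this depends only on the function field of $X$ over that of $C$. A birational map between the geometric generic fibers is defined over a finite cover of $C$. Passing to that cover does not change the special fibers, and hence preserves our hypotheses. So we can assume that $v(X)=v(X')$. By Lemmas \ref{tsen}, \ref{volume}(c) and \ref{vanish}, we have $v(X)=[X_0]$ and $v(X')=[X_0']$. Thus $X_0$ and $X_0'$ are birational.

The definition shows that $v(X\times\P^k)$ is obtained from $v(X)$ by multiplying each term by $\P^k$. This gives the statement on stable birational equivalence. For the last statement, take $X'=C\times\P^n$.
\end{proof}

\section{The examples}

\begin{theorem}
\label{example}
For every $s\geq 2$, there is a flat projective morphism $X\arrow A^1$ of relative dimension $2^s+s-1$, with $X$ smooth, such that:
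\begin{enumerate}
\item[(1)] all fibers over $A^1-0$ are smooth and rational;
\item[(2)] $X_0$ is a normal variety with hypersurface singularities, and is not stably rational;
\item[(3)] the singular locus of $X_0$ is isomorphic to $\P^s$, its generic point has rank $2^s$, and every other singular point $x$ satisfies $\rho(x)>2^{\dim x}$ and $\rho(x)\geq 2^s-s$.
\end{enumerate}
\end{theorem}

Thus the inequality $\rho(x)>2^{\dim x}$ in Theorem \ref{main} cannot be relaxed even at a single point.

\begin{proof}
Put $r=2^s$, and choose an integer $e$ with $2e\geq 2^s+s-1$. Let $(q_{ij})$ be a very general symmetric $r\times r$ matrix of forms of degree $2e$ on $\P^s$. The hypersurface
$$Q=\Big\{\sum q_{ij}x_ix_j=0\Big\}\subset\P^s\times\P^{r-1}$$
is smooth and irreducible. By Schreieder's theorem, a very general hypersurface of bidegree $(d,2)$ in $\P^s\times\P^{2^s-1}$ with $d\geq 2^s+s-1$ is not stably rational \cite[Theorem 3]{Schreieder}. So $Q$ is not stably rational.

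Let $P\arrow\P^s$ be the bundle of lines in $O^{\oplus r}\oplus O(e)$, with fiber coordinates $x_1,\ldots,x_r,w$. Define $X\subset P\times A^1$ by
$$\sum q_{ij}x_ix_j=tw^2.$$
Every fiber is a divisor in $P$, so the family is flat. Along $w=0$, both $X$ and all its fibers are smooth, because $Q$ is smooth. Where $w\neq 0$, the derivative with respect to $t$ shows that $X$ is smooth, and the derivative with respect to $w$ shows that $X_t$ is smooth for $t\neq 0$.

For $t\neq 0$, the generic fiber of $X_t\arrow\P^s$ is a smooth quadric defined by a form in $2^s+1$ variables. It has a rational point by the Tsen--Lang theorem, and so $X_t$ is rational.

The fiber $X_0$ is the fiberwise cone over $Q$. The complement of the section $S=\{x_1=\cdots=x_r=0\}$ is a line bundle over $Q$. Hence $X_0$ is irreducible and not stably rational, and its singular locus is $S\cong\P^s$. It is normal, because it is a hypersurface and $S$ has codimension $r-1\geq 3$.

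The rank of a point $x\in S$ is the rank of the matrix $(q_{ij}(x))$, which is $2^s$ at the generic point. Symmetric matrices of corank at least $k$ have codimension $k(k+1)/2$. Since $O(2e)$ is globally generated and our matrix is general, the corresponding locus in $\P^s$ has the same codimension or is empty. So a point $x$ of codimension $j$ in $S$ has $\rho(x)\geq 2^s-j\geq 2^s-s$. Finally, $2^s-j>2^{s-j}$ whenever $1\leq j\leq s$ and $s\geq 2$.
\end{proof}

\section{A converse for smooth varieties}

By an {\it open condition on singularities }we mean a property $\mathcal{P}$ of pairs $(Y,y)$, with $Y$ a scheme of finite type over $\C$ and $y$ a closed point, such that:
\begin{enumerate}
\item[(i)] $\mathcal{P}$ is unchanged by passing to an \'etale neighborhood of $y$;
\item[(ii)] if $(Y,y)$ satisfies $\mathcal{P}$, then so does $(Y\times A^1,(y,0))$;
\item[(iii)] for a flat morphism to a smooth curve, the closed points of the total space at which the fiber satisfies $\mathcal{P}$ form a Zariski open set.
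\end{enumerate}
For complete intersections, examples include being terminal, being smooth in codimension $k$, and being either smooth or a hypersurface singularity of rank at least $k$, for any fixed $k$.

\begin{theorem}
\label{converse}
Let $\mathcal{P}$ be an open condition on singularities which holds at some singular point of a local complete intersection. Then there is a flat projective family over $A^1$ whose fibers satisfy $\mathcal{P}$ at every closed point, such that the fibers over $A^1-0$ are smooth and rational and the fiber over $0$ is not stably rational.
\end{theorem}

Together with \cite{KT}, this classifies the open conditions on complete intersection singularities under which rationality specializes in all dimensions: they are exactly the ones that imply smoothness.

\begin{proof}
We first show that $\mathcal{P}$ holds for some ordinary double point. Write the given singularity as the origin in $\{F_1=\cdots=F_c=0\}\subset A^N$, where the $F_i$ are polynomials which form a regular sequence at the origin. Their differentials there are dependent, so we can assume that $dF_c(0)=0$. Consider the family
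$$F_i+tz_i=0\quad (1\leq i<c),\qquad F_c+t(z_1^2+\cdots+z_N^2)=0,$$
which is flat near $(z,t)=(0,0)$. For general $t$, the linear parts of the first $c-1$ equations are independent, and the quadratic part of the last is nondegenerate on their common kernel. (Divide by $t$ and let $t$ tend to infinity.) So the origin is an ordinary double point of the general fiber, of rank $\rho=N-c+1$. By (iii) and (i), $\mathcal{P}$ holds at the vertex of the cone $x_1^2+\cdots+x_{\rho}^2=0$ in $A^{\rho}$. By (ii), it holds at the origin of the hypersurface with the same equation in $A^{\rho+k}$, for every $k\geq 0$.

Now let $F$ be any polynomial of order 2 at the origin whose quadratic part has rank at least $\rho$. Choose linear coordinates $(x_1,\ldots,x_{\rho},z_1,\ldots,z_k)$ such that the quadratic part of $F(x,0)$ is $\sum x_i^2$. The equation
$$t^{-2}F(tx,t^2z)=0$$
defines a flat family over $A^1$. Its fiber over $0$ is $\sum x_i^2=0$, and its other fibers are isomorphic to $F=0$ by maps fixing the origin. So $\{F=0\}$ satisfies $\mathcal{P}$ at the origin. In the same way, the family $\sum x_i^2+tx_1=0$ shows that smooth points of dimension at least $\rho-1$ satisfy $\mathcal{P}$.

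Choose $s\geq 2$ with $2^s-s\geq\rho$. Near each singular point, the special fiber in Theorem \ref{example} is a hypersurface in affine space with a singularity of rank at least $\rho$. So all fibers of that family satisfy $\mathcal{P}$ everywhere.
\end{proof}

\section{Double points along a smooth subvariety}

In Theorem \ref{example}, the total space is smooth and $X_0$ has transversally ordinary double points along a dense open subset of its singular locus. The rank drops only along a divisor of the singular locus. We conclude by showing that such a drop cannot be avoided.

\begin{theorem}
\label{nodes}
Let $X\arrow C$ be a family with $X$ smooth and $X_0$ a normal variety. Suppose that the singular locus $S$ of $X_0$ is smooth and that the Hessian of $t$ is nondegenerate on the normal bundle of $S$ in $X$. If the geometric generic fiber is rational or stably rational, then so is $X_0$.
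\end{theorem}

Here the singular points need not be split, so their contributions to $v$ need not vanish. We show that they cannot supply a rational term.

\begin{proof}
Let $S_i$ be the components of $S$. The Hessian gives a nondegenerate quadratic form $q_i$ on the normal bundle of $S_i$, which has rank at least 3 because $X_0$ is normal. Let $Q_i$ and $Q_i'$ be the smooth quadric bundles over $S_i$ defined by $q_i$ and $q_i\perp\langle -1\rangle$.

Choose a finite cover $C'\arrow C$ over which the generic fiber becomes rational (or stably rational). After enlarging it, we have $t=\tau^{2m}$ for a local parameter $\tau$ at a point over $0$. Transversally to $S_i$, the variety $X'=X\times_CC'$ has the analytic form $\sum x_j^2=\tau^{2m}$, which is resolved by blowing up the singular locus $m$ times. The exceptional divisors over $S_i$ form a chain attached to the strict transform of $X_0$. The first $m-1$ are birational to $Q_i\times\P^1$, the last is $Q_i'$, and each of the $m$ intersections is isomorphic to $Q_i$. Therefore
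$$v(X')=[X_0]+\sum_i\big([Q_i']-[Q_i\times\P^1]\big).$$
The coefficients of the rational (or stably rational) classes on the left add up to 1. So it suffices to prove that if $Q_i'$ is stably rational, then it is birational to $Q_i\times\P^1$.

Drop the index $i$, and suppose that $Q'$ is stably rational. Write $k=\C(S)$, $F=\C(Q')$, $r=\dim q$ and $q'=q\perp\langle -1\rangle$. Since $Q'$ is smooth, proper and stably rational, any two of its $F$-points are joined by a chain of morphisms $\P^1_F\arrow Q'_F$ \cite[Proposition 10]{CTS}. Apply this to the generic point and a complex point, and pull $q$ back to the chain. By Harder's theorem, a nondegenerate quadratic form over $A^1_F$ is extended from $F$ \cite[Theorem 6.3.3]{Scharlau}. It follows that $q_F$ is isometric to a form defined over $\C$. So $q_F$ and $q'_F$ both have maximal Witt index.

If $q'$ is isotropic over $k$, then $F$ is purely transcendental over $k$, and so $q$ is isotropic over $k$ as well. In this case, $Q'$ and $Q\times\P^1$ are both birational to $S\times\P^{r-1}$.

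Suppose that $q'$ is anisotropic over $k$. We use three standard facts \cite[Theorems X.4.5, X.4.14, X.1.8]{Lam}. An anisotropic form does not become hyperbolic over the function field of a form of larger dimension. An anisotropic form which becomes hyperbolic over its own function field is similar to a Pfister form. And every nonzero value of a Pfister form is a similarity factor.

The first fact, applied to $q$, shows that $r$ is odd. By the second, $q'$ is then similar to $\varphi\perp -a\varphi$, for some $a\in k^*$ and some Pfister form $\varphi$ of dimension $d=(r+1)/2\geq 2$. By the third fact and Witt's theorem, the similarities of $q'$ act transitively on anisotropic vectors. So $q$ is similar to $\varphi\perp -a\psi$, for a subform $\psi$ of $\varphi$ of dimension $d-1$.

For any subform $\psi$ of $\varphi$ of dimension $l\geq 1$, project the quadric $\varphi(x)=a\psi(y)$ to the space $\P^{l-1}$ with coordinates $y$. Over the function field of $\P^{l-1}$, the element $\psi(y)$ is a similarity factor of $\varphi$. Hence this quadric is birational over $k$ to $\{\varphi(z)=a\}\times\P^{l-1}$. Taking $l=d$ and $l=d-1$, we find that $Q'$ is birational to $Q\times\P^1$.
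\end{proof}

\end{document}
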